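\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\seq}{\subseteq}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Counting Koszul Cycles and Syzygies of Canonical Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of Voisin's Theorem on the syzygies of a general canonical curve of any genus. Both parities are treated on a K3 surface of Picard rank one, with a single rank two bundle. The cohomology of a projective bundle bounds the dimension of the space of Koszul cycles, and the bound equals the dimension of the space of boundaries. Odd genus costs only one further lemma, on eigenvectors. The method also recovers Kemeny's description of the last linear syzygy space in even genus.
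\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
The purpose of this paper is to prove Green's Conjecture for general curves by a dimension count, carried out in the same way in even and in odd genus.\smallskip

For a line bundle $L$ on a projective variety $X$, with $V=\HH^0(X,L)$, the space $\KK_{j,1}(X,L)$ of linear syzygies is the middle cohomology of the Koszul complex
$$\Wedge^{j+1}V \xrightarrow{\ \delta\ } \Wedge^{j}V\otimes V \longrightarrow \Wedge^{j-1}V\otimes \HH^0(X,L^{\otimes 2}).$$
Green \cite{green} predicted which of these spaces vanish for a canonical curve. For general curves his prediction comes down to the following statement, proved by Voisin \cite{V1}, \cite{V2}.

\begin{thm}[Voisin]\label{generic}
If $C$ is a general complex curve of genus $g\geq 2$ and $k=\lfloor g/2\rfloor$, then $\KK_{k,1}(C,\omega_C)=0$.
\end{thm}

The known proofs are of two kinds. Those of the first kind use Lazarsfeld--Mukai bundles on K3 surfaces. Voisin's argument in even genus takes place on a Hilbert scheme of points. Kemeny \cite{K1} replaced it with a calculation involving secant bundles on a blow-up, and Rathmann \cite{rathmann} then did without the blow-up. Odd genus has been much harder. In \cite{V2}, \cite[\S 3]{K1} and \cite{K2}, one passes to a nodal K3 surface of genus $g+1$, proves the even genus theorem there, determines the last syzygy space, and follows that space under projection from the node. Proofs of the second kind degenerate to a tangent developable \cite{AFPRW} or a K3 carpet \cite{RS}, identify its syzygies with a graded piece of a Koszul module, and prove a vanishing theorem for such modules. Park \cite{park} shortened this route by means of the secant variety of the rational normal curve. These latter proofs also give results in positive characteristic, which we do not pursue.\smallskip

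We deduce Theorem \ref{generic} from the corresponding statement for K3 surfaces. This statement is also known; our contribution is its proof.

\begin{thm}\label{K3}
Let $X$ be a complex K3 surface with $\Pic(X)=\mathbb{Z}[L]$, where $L$ is ample and $(L)^2=2g-2$. If $g\in\{2k,2k+1\}$ with $k\geq 2$, then $\KK_{k,1}(X,L)=0$.
\end{thm}

Here is the argument. The surface carries a rank two bundle $E$ with $k+2$ sections, and the universal zero locus $\ZZ\seq X\times\PP(\HH^0(E))$ is a $\PP^{k-1}$-bundle over $X$. We restrict Koszul cycles to the linear spans of the zero schemes of the sections. Since $\OO(-1),\ldots,\OO(-k+1)$ have no cohomology on $\PP^{k-1}$, the kernel of the restriction map has dimension at most $\binom{2k+1}{k}$. In even genus the target of the map is zero. In odd genus its image consists of forms of degree $k$ on $\PP(\HH^0(E))$, because an endomorphism of $\C^{k+1}$ with $k+2$ eigenvectors in general position is a scalar. So the space of cycles has dimension at most
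$$\binom{2k+1}{k}\quad\text{if } g=2k,\qquad\qquad 2\binom{2k+1}{k}\quad\text{if } g=2k+1.$$
In each case this equals $\binom{g+1}{k+1}$, the dimension of the space of boundaries. There is no blow-up, singular surface, Koszul module or plethysm in the proof, and no connecting map in cohomology has to be identified.\smallskip

The closest earlier works are \cite{K1} and \cite{rathmann}. The use of $E$ and its space of sections is due to Voisin. From Kemeny we take the idea of resolving an exterior power of the kernel bundle by symmetric powers, and of controlling these through the sequence (\ref{symG}) below. Restricting the Koszul complex to $\ZZ$ is Rathmann's idea, and Lemma \ref{scalar} is an elementary form of part of \cite[Prop.\ 4.3]{rathmann}. Rathmann sets up both parities, but points out that his proof does not extend to odd genus, as restriction is no longer injective on sections. What we add is Proposition \ref{key}, which bounds the kernel by projecting $\ZZ$ to the surface, and the observation that this bound makes injectivity unnecessary.\smallskip

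The proof of Theorems \ref{generic} and \ref{K3} occupies Sections \ref{even} and \ref{odd}. In Section \ref{last} we use the same tools to reprove the structure theorem of \cite{K1}. For a subspace $V'\seq V$, let $\KK_{j,1}(X,L,V')\seq \KK_{j,1}(X,L)$ consist of the classes having a representative in $\Wedge^jV'\otimes V$.

\begin{thm}[Kemeny]\label{veronese}
In the setting of Theorem \ref{K3}, suppose $g=2k$ and let $E$ be the Lazarsfeld--Mukai bundle of a $g^1_{k+1}$ on a smooth curve in $|L|$. There is an isomorphism
$$\Phi:\Sym^{k-2}\HH^0(E)\xrightarrow{\ \sim\ }\KK_{k-1,1}(X,L),$$
natural up to a scalar, such that for each nonzero $s\in\HH^0(E)$, with zero scheme $Z(s)$,
$$\KK_{k-1,1}\big(X,L,\HH^0(L\otimes I_{Z(s)})\big)=\C\cdot\Phi(s^{k-2}).$$
Thus these spaces are lines, and they define the Veronese map of degree $k-2$ on $\PP(\HH^0(E))$.
\end{thm}

The Geometric Syzygy Conjecture in even genus is deduced from this theorem in \cite[\S 2]{K1}, using an argument of Voisin. We have nothing to add to that deduction.

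\subsection{Preliminaries}\label{prelim}
All varieties are complex. We use the following standard facts.\smallskip

\noindent (a) An exact sequence $0\to F_1\to F_2\to F_3\to 0$ of vector bundles induces, functorially, exact sequences \cite[\S V]{ABW}
\begin{equation}\label{wedge}
0\to \Sym^jF_1\to F_2\otimes\Sym^{j-1}F_1\to\cdots\to\Wedge^{j-1}F_2\otimes F_1\to\Wedge^jF_2\to\Wedge^jF_3\to 0.
\end{equation}
If $F_1$ is a line bundle, then $0\to \Sym^{j-1}F_2\otimes F_1\to\Sym^jF_2\to\Sym^jF_3\to 0$ is exact.\smallskip

\noindent (b) Let $p:\PP(N)\to X$ be the bundle of lines in a vector bundle $N$ of rank $k\geq 2$, and let $m>0$. Then $\mathrm{R}^ip_*\OO(-m)=0$ unless $i=k-1$ and $m\geq k$, in which case it is $\Sym^{m-k}N\otimes\det N$, \cite[III, Ex.\ 8.4]{hartshorne}.\smallskip

\noindent (c) (Cayley--Bacharach.) Suppose the zero scheme of a section of a rank two bundle $E$ on a K3 surface is finite and reduced. A section of $\det E$ vanishing at all but one of its points vanishes at all of them, \cite[Thm.\ 5.1.1]{HL}.\smallskip

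\noindent (d) For each $g\geq 2$ there is a K3 surface $X$ with $\Pic(X)=\mathbb{Z}[L]$, $L$ ample and $(L)^2=2g-2$. On any such surface $L$ is globally generated, and a smooth $C\in|L|$ has genus $g$ and $\omega_C\simeq L_{|_C}$, see \cite{huybrechts}. Every line bundle $A$ on such a curve satisfies $h^0(A)\,h^1(A)\leq g$, \cite[Cor.\ 1.4]{BNP}. Moreover $\KK_{j,1}(X,L)\simeq\KK_{j,1}(C,\omega_C)$, by the Lefschetz theorem \cite[Thm.\ 3.b.7]{green}.\smallskip

The vanishing of $\KK_{k,1}(C,\omega_C)$ is an open condition on the irreducible moduli space of curves. So, by (d), Theorem \ref{K3} implies Theorem \ref{generic} for $g\geq 4$. For $g=2,3$, Theorem \ref{generic} says that no quadric contains the canonical image of $C$. This is clear, the image being $\PP^1$ itself or a smooth plane quartic.

\section{Voisin's Theorem in Even Genus}\label{even}
Let $(X,L)$ be as in Theorem \ref{K3}. The parity of $g$ plays no role until the last lines of this section. Set $V:=\HH^0(L)$, of dimension $g+1$, and define the kernel bundle $M$ by
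$$0\to M\to V\otimes\OO_X\to L\to 0.$$
For $x\in X$, let $\xi_x\in V^{\vee}$ be evaluation at $x$, with respect to some basis of the fibre $L_x$. View elements of $\Wedge^jV\otimes V$ as linear maps $V^{\vee}\to\Wedge^jV$, and write $\iota$ for contraction. Then $\delta w$ is the map $\xi\mapsto\iota_{\xi}w$, so $\delta$ is injective. An element $a$ is a Koszul cycle if and only if $\iota_{\xi_x}a(\xi_x)=0$, that is $a(\xi_x)\in\Wedge^jM_x$, for all $x$. This gives the usual description \cite{VBT}
\begin{equation}\label{koszul}
\KK_{j,1}(X,L)=\HH^0(X,\Wedge^jM\otimes L)\big/\,\delta\big(\Wedge^{j+1}V\big).
\end{equation}
Theorem \ref{K3} therefore amounts to the inequality
\begin{equation}\label{goal}
h^0(X,\Wedge^kM\otimes L)\leq\binom{g+1}{k+1}.
\end{equation}

We first recall the Lazarsfeld--Mukai bundle. Fix a smooth $C\in|L|$. As $g\geq 2k$, there is a line bundle $A$ on $C$ of degree $g-k+1$ with $h^0(A)\geq 2$, \cite[V, (1.1)]{ACGH}. Riemann--Roch gives $h^1(A)=h^0(A)+k-2$, so (d) forces $h^0(A)=2$ and $h^1(A)=k$. If $x$ were a base point of $A$, respectively of $\omega_C\otimes A^{-1}$, then $A(-x)$, respectively $A(x)$, would have $h^0h^1=2(k+1)$, respectively $3k$. Both numbers exceed $g$, so $A$ and $\omega_C\otimes A^{-1}$ are globally generated. The rank two bundle $E$ is defined by the first of the mutually dual sequences
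\begin{gather*}
0\to E^{\vee}\to\HH^0(A)\otimes\OO_X\to A\to 0,\\
0\to\HH^0(A)^{\vee}\otimes\OO_X\to E\to\omega_C\otimes A^{-1}\to 0,
\end{gather*}
and has $\det E=L$ and $c_2(E)=g-k+1$, \cite[\S 1]{BNP}. Since $\HH^1(\OO_X)=0$, the first sequence gives $\HH^0(E^{\vee})=\HH^1(E^{\vee})=0$, and the second shows that $E$ is globally generated and that $U:=\HH^0(E)$ has dimension $k+2$. For $s,t\in U$ we write $[s,t]\in V$ for the section $s\wedge t$ of $\det E$.

\begin{lem}\label{sections}
For nonzero $s\in U$, the zero scheme $Z(s)$ is finite of length $g-k+1$, and $t\mapsto[s,t]$ induces an isomorphism from $U/\C s$ onto $G_s:=\HH^0(L\otimes I_{Z(s)})\seq V$.
\end{lem}
\begin{proof}
Every curve on $X$ lies in $|mL|$ for some $m\geq 1$, and $\HH^0(E\otimes L^{-1})=\HH^0(E^{\vee})=0$. So $s$ does not vanish on a curve. Now take sections in $0\to\OO_X\to E\to L\otimes I_{Z(s)}\to 0$.
\end{proof}

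Let $\PP\simeq\PP^{k+1}$ be the space of lines in $U$. By the lemma, the spaces $G_s$ are the fibres of a rank $k+1$ subbundle $G\seq V\otimes\OO_{\PP}$, isomorphic to $\big(U\otimes\OO(-1)\big)/\OO(-2)$. By (a), we have for $i\geq 1$ the exact sequence
\begin{equation}\label{symG}
0\to\Sym^{i-1}U\otimes\OO(-i-1)\to\Sym^iU\otimes\OO(-i)\to\Sym^iG\to 0.
\end{equation}

Next, define the rank $k$ bundle $N$ by
$$0\to N\to U\otimes\OO_X\to E\to 0.$$
Then $\det N\simeq L^{-1}$. The defining sequences, together with $\HH^1(\OO_X)=0$, give
$$\HH^0(X,M)=0,\qquad \HH^1(X,N)=0.$$
The universal zero scheme $\ZZ=\{(x,[s])\mid s(x)=0\}\seq X\times\PP$ is the projective bundle $\PP(N)$. Let $p:\ZZ\to X$ and $q:\ZZ\to\PP$ be the projections. We keep the same symbol for a bundle on $X$ or $\PP$ and for its pullback to $\ZZ$, and $F(m)$ means $F\otimes q^*\OO_{\PP}(m)$.\smallskip

If $s(x)=0$, then every element of $G_s$ vanishes at $x$. Hence $G$ is a subbundle of $M$ on $\ZZ$. The quotient $\Gamma:=M/G$ has rank $g-k-1$, and we have \emph{restriction maps}
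$$\rho_j:\ \HH^0(X,\Wedge^jM\otimes L)=\HH^0(\ZZ,\Wedge^jM\otimes L)\longrightarrow\HH^0(\ZZ,\Wedge^j\Gamma\otimes L).$$

\begin{prop}\label{key}
For $g=2k$ and for $g=2k+1$, we have $\dim\Ker\rho_k\leq\binom{2k+1}{k}$.
\end{prop}
\begin{proof}
Put $F_i:=\Wedge^{k-i}M\otimes L$. By (\ref{wedge}), we have the exact sequence
$$0\to F_k\otimes\Sym^kG\to\cdots\to F_1\otimes G\to\Wedge^kM\otimes L\to\Wedge^k\Gamma\otimes L\to 0$$
on $\ZZ$. Breaking it into short exact sequences and then using (\ref{symG}), we get
\begin{align*}
\dim\Ker\rho_k&\leq\sum_{i=1}^k h^{i-1}(\ZZ,F_i\otimes\Sym^iG)\\
&\leq\sum_{i=1}^k\Big(\dim\Sym^iU\cdot h^{i-1}\big(F_i(-i)\big)+\dim\Sym^{i-1}U\cdot h^{i}\big(F_i(-i-1)\big)\Big).
\end{align*}
Each $F_i$ is pulled back from $X$, so by (b) the bundle $F_i(-m)$ has no cohomology for $0<m<k$. This leaves three groups, one for $i=k-1$ and two for $i=k$. By (b) and $\det N\simeq L^{-1}$, they are
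\begin{align*}
\HH^{k-1}\big(\ZZ,M\otimes L(-k)\big)&\simeq\HH^0(X,M)=0,\\
\HH^{k}\big(\ZZ,L(-k-1)\big)&\simeq\HH^1(X,N)=0,\\
\HH^{k-1}\big(\ZZ,L(-k)\big)&\simeq\HH^0(X,\OO_X)=\C.
\end{align*}
The last of these occurs with coefficient $\dim\Sym^kU=\binom{2k+1}{k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{K3} for $g=2k$]
The bundle $\Gamma$ has rank $k-1$, so $\rho_k=0$. Proposition \ref{key} gives $h^0(\Wedge^kM\otimes L)\leq\binom{2k+1}{k}=\binom{g+1}{k+1}$, which is (\ref{goal}).
\end{proof}

\section{Voisin's Theorem in Odd Genus}\label{odd}
In odd genus we must also bound the image of $\rho_k$. We state the lemma for both parities, as it is used again in Section \ref{last}. The bundle $W:=(V\otimes\OO_{\PP})/G$ has rank $n:=g-k$, and $\det W\simeq(\det G)^{-1}\simeq\OO_{\PP}(k)$. On $\ZZ$ we have the exact sequence $0\to\Gamma\to W\to L\to 0$, and contraction with $W\to L$ identifies $q^*\det W$ with $\Wedge^{n-1}\Gamma\otimes L$.

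\begin{lem}\label{scalar}
The image of $\rho_{n-1}$ lies in the subspace $q^*\HH^0(\PP,\det W)$ of $\HH^0(\ZZ,q^*\det W)$.
\end{lem}
\begin{proof}
Let $a\in\Wedge^{n-1}V\otimes V$ be a Koszul cycle, and let $\bar a$ be the section of $\Wedge^{n-1}W\otimes W$ it induces on $\PP$. Contraction gives $W^{\vee}\otimes\det W\simeq\Wedge^{n-1}W$, so we may regard $\bar a$ as a morphism
$$\bar a:W^{\vee}\to W^{\vee}\otimes\det W.$$
If $s(x)=0$, then $\xi_x$ lies in $W_s^{\vee}=G_s^{\perp}$. The cycle condition $\iota_{\xi_x}a(\xi_x)=0$ says that $\xi_x$ is an eigenvector of $\bar a_s$. By our identifications, the eigenvalue, an element of $\det W_s$, is the value of $\rho_{n-1}(a)$ at $(x,[s])$.

Let $s$ be general. As $\ZZ$ is smooth, the fibre $Z(s)$ of $q$ is reduced, so it consists of $n+1$ distinct points. Their evaluation functionals span the $n$-dimensional space $G_s^{\perp}$, and by (c) each lies in the span of the others. Hence they satisfy a unique linear relation, and all of its coefficients are nonzero. Applying $\bar a_s$ to this relation shows that the $n+1$ eigenvalues agree, so $\bar a_s$ is a scalar. Being a scalar is a closed condition on $[s]$. Therefore $\bar a=\mathrm{id}\otimes f$ for some $f\in\HH^0(\PP,\det W)$, and $\rho_{n-1}(a)=q^*f$.
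\end{proof}

\begin{proof}[Proof of Theorem \ref{K3} for $g=2k+1$]
Now $n-1=k$. By Proposition \ref{key} and Lemma \ref{scalar},
$$h^0(\Wedge^kM\otimes L)\leq\binom{2k+1}{k}+h^0\big(\PP^{k+1},\OO(k)\big)=\binom{2k+1}{k}+\binom{2k+1}{k+1}=\binom{g+1}{k+1},$$
which is (\ref{goal}).
\end{proof}

This finishes the proof of Theorem \ref{generic} in every genus.

\section{The Last Syzygy Space in Even Genus}\label{last}
We now prove Theorem \ref{veronese}. Throughout this section $g=2k$, so $W$ has rank $n=k$. Fix a nonzero $\tau\in\det U$; this fixes the isomorphism $\det N\simeq L^{-1}$.

\begin{lem}\label{complement}
The natural map $\Ker\rho_{k-1}\to\KK_{k-1,1}(X,L)$ is an isomorphism.
\end{lem}
\begin{proof}
By (\ref{symG}), the bundles $\Sym^iG$ have no cohomology on $\PP\simeq\PP^{k+1}$ for $1\leq i\leq k$. So (\ref{wedge}), applied to $G\seq V\otimes\OO_{\PP}$, shows that $\Wedge^kV\to\HH^0(\PP,\det W)$ is an isomorphism. Its composition with the injection $q^*$ is $\rho_{k-1}\circ\delta$. By Lemma \ref{scalar}, the boundaries thus map isomorphically onto the image of $\rho_{k-1}$, and so form a complement to its kernel. Now use (\ref{koszul}).
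\end{proof}

We compute this kernel as in Proposition \ref{key}, with an extra parameter which will let us recognize $s^{k-2}$. Let $X^{\circ}\seq X$ be open and let $T\seq U\otimes\OO_{X^{\circ}}$ be a subbundle containing $N$. On $p^{-1}(X^{\circ})$ we have the subbundle $G_T:=T(-1)/\OO(-2)$ of $G$, whose fibre at $(x,[t])$ is $[t,T_x]$. Set
$$\mathcal{K}_T:=\Ker\big(\Wedge^{k-1}M\otimes L\to\Wedge^{k-1}(M/G_T)\otimes L\big).$$

\begin{lem}\label{push}
There are isomorphisms $p_*\mathcal{K}_T\simeq\Sym^{k-2}T$, compatible with inclusions $T\seq T'$ and with shrinking $X^{\circ}$.
\end{lem}
\begin{proof}
By (\ref{wedge}), $\mathcal{K}_T$ is resolved by the bundles $\Wedge^{k-1-i}M\otimes L\otimes\Sym^iG_T$ for $1\leq i\leq k-1$. The sequence (\ref{symG}) holds with $T$ and $G_T$ in place of $U$ and $G$. By (b), all direct images of the terms with $i\leq k-2$ vanish, and the connecting maps give isomorphisms
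$$p_*\mathcal{K}_T\simeq\mathrm{R}^{k-2}p_*\big(L\otimes\Sym^{k-1}G_T\big)\simeq\Sym^{k-2}T\otimes\mathrm{R}^{k-1}p_*\big(L(-k)\big)\simeq\Sym^{k-2}T.$$
All the sequences used are functorial in $T$.
\end{proof}

Taking $T=U\otimes\OO_X$ and passing to global sections, we obtain the isomorphism
$$\Phi:\Sym^{k-2}U\simeq\Ker\rho_{k-1}\simeq\KK_{k-1,1}(X,L).$$
From now on, fix a nonzero $s\in U$ and set $X^{\circ}:=X\setminus Z(s)$.

\begin{lem}\label{atmost}
We have $\dim\KK_{k-1,1}(X,L,G_s)\leq 1$.
\end{lem}
\begin{proof}
Over $X^{\circ}$, the map $t\mapsto[s,t]$ identifies $N$ with the kernel of $G_s\otimes\OO\to L$. As $Z(s)$ has codimension two, the space of cycles in $\Wedge^{k-1}G_s\otimes V$ is therefore
$$\HH^0(X^{\circ},\Wedge^{k-1}N\otimes L)\simeq\HH^0(X,N^{\vee})\simeq U^{\vee},$$
where the last step uses $\HH^0(E^{\vee})=\HH^1(E^{\vee})=0$. This space has dimension $k+2$ and contains the $(k+1)$-dimensional space of boundaries $\delta(\Wedge^kG_s)$.
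\end{proof}

It remains to write down one cycle. It is a form of the familiar syzygy attached to a section of a rank two bundle, compare \cite{V2}, \cite{AN}, \cite{bothmer}.

\begin{proof}[Proof of Theorem \ref{veronese}]
For $u_1,\ldots,u_m\in U$, put
$$\theta(u_1,\ldots,u_m):=\sum_{i<j}(-1)^{i+j-1}\,[u_i,u_j]\wedge\bigwedge_{\ell\neq i,j}[s,u_{\ell}]\ \in\ \Wedge^{m-1}V.$$
This expression is multilinear and alternating. For $m=k$ it restricts to a morphism $\det N\to\Wedge^{k-1}M$, that is, to a cycle $b\in\HH^0(\Wedge^{k-1}M\otimes L)$. Explicitly, let $x\in X^{\circ}$, let $t_1,\ldots,t_k$ be a basis of $N_x$, and choose $v\in U$ with $s\wedge v\wedge t_1\wedge\cdots\wedge t_k=\tau$. If $\xi_x$ is scaled so that $\xi_x([s,v])=1$, then
$$b(\xi_x)=\theta(t_1,\ldots,t_k).$$
By Lemmas \ref{complement} and \ref{atmost}, the theorem follows from the next three claims.\smallskip

\emph{The cycle $b$ lies in $\Ker\rho_{k-1}$, and its class is a multiple of $\Phi(s^{k-2})$.} Let $T:=N\oplus\OO\cdot s$ on $X^{\circ}$. Every summand of $\theta(t_1,\ldots,t_k)$ has a factor in $[t_1,T_x]$, and $t_1$ can be any nonzero vector of $N_x$. So $b$ restricts to a section of $p_*\mathcal{K}_T$ on $X^{\circ}$. In particular $\rho_{k-1}(b)=0$. By Lemma \ref{push}, the element of $\Sym^{k-2}U$ corresponding to $b$ lies in $\Sym^{k-2}T_x$ for all $x\in X^{\circ}$, hence in $\Sym^{k-2}(\bigcap_xT_x)$. If $u\in\bigcap_xT_x$, then $[s,u]$ vanishes on $X^{\circ}$, so $u\in\C s$ by Lemma \ref{sections}.\smallskip

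\emph{The class of $b$ lies in $\KK_{k-1,1}(X,L,G_s)$.} Choose $u_1,\ldots,u_{k+1}$ with $s\wedge u_1\wedge\cdots\wedge u_{k+1}=\tau$, and put $w:=\theta(u_1,\ldots,u_{k+1})\in\Wedge^kV$. If one of the arguments is replaced by $s$, the value of $\theta$ lies in $\Wedge^kG_s$. So $w$ is independent of the choice modulo $\Wedge^kG_s$, and in particular $w\equiv\theta(v,t_1,\ldots,t_k)$. In this last expression, $[s,v]$ is the only bracket which does not vanish at $x$. Hence
$$\iota_{\xi_x}w\equiv-\theta(t_1,\ldots,t_k)=-b(\xi_x)\pmod{\Wedge^{k-1}G_s}.$$
The functionals $\xi_x$, $x\in X^{\circ}$, span $V^{\vee}$, so $b+\delta w\in\Wedge^{k-1}G_s\otimes V$.\smallskip

\emph{The cycle $b$ is nonzero.} Otherwise $\iota_{\xi}w\in\Wedge^{k-1}G_s$ for all $\xi\in V^{\vee}$. Take $y\in Z(s)$. Since $\xi_y$ kills $G_s$, we get $\iota_{\xi}\iota_{\xi_y}w=0$ for all $\xi$. As $k\geq 2$, it follows that
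$$0=\iota_{\xi_y}w=\sum_{i<j}(-1)^{i+j-1}\,\xi_y([u_i,u_j])\bigwedge_{\ell\neq i,j}[s,u_{\ell}].$$
The wedge products on the right form a basis of $\Wedge^{k-1}G_s$, so every $[u_i,u_j]$ vanishes at $y$. This is impossible, because $E$ is globally generated and $s(y)=0$.
\end{proof}

\end{document}
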